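\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbb C}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\O{\mathscr O}\def\T{{\bf T}}\def\t{\mathfrak t}\def\vt{\vartheta}
\DeclareMathOperator{\mC}{mC}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\depth}{depth}

\title{Positivity in elliptic Schubert calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a positivity theorem for the structure constants of equivariant elliptic Schubert calculus on $G/B$, in all Lie types. It holds for every value $0<q<1$ of the modular parameter, in every alcove of K\"ahler parameters outside a collar along the walls, and it includes the non-equivariant case. A collar is necessary. We also determine exactly which constants are strictly positive. As $q\to0$, the constants become, up to explicit factors, Hilbert series of twisted Hodge modules. The characteristic varieties of these modules are monotone in the Bruhat order, and this carries positivity from the cusp to all $q$.
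\end{abstract}

\maketitle

\section{Introduction}

The structure constants of Schubert calculus have predictable signs. In cohomology they count points. The corresponding theorems in equivariant cohomology, $K$-theory and equivariant $K$-theory are due to Graham \cite{Gr}, Brion \cite{Br} and Anderson--Griffeth--Miller \cite{AGM}. In this paper we prove such a theorem in the next theory of the hierarchy, the elliptic one.

The elliptic Schubert classes are those of Rim\'anyi--Weber \cite{RW} and Kumar--Rim\'anyi--Weber \cite{KRW}. They are Borisov--Libgober classes \cite{BL} of Schubert varieties with boundary divisors. They depend on the equivariant parameters, on $h$, on the modular parameter $q$, and on K\"ahler parameters which record the boundary. When two classes are multiplied, the K\"ahler parameters add, up to a shift. The structure constants are then alternating sums of quotients of theta functions, with poles along the walls of an affine Weyl group. They change sign across these walls, so the first task is to find the right statement.

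Write all parameters as real powers of $q$, with $h=q^\eta$. Theorem \ref{main} says that the structure constants are nonnegative, for every $q\in(0,1)$, provided that $h<e^\alpha\le1$ for the positive roots $\alpha$, and that the K\"ahler exponents stay at distance at least $C\eta$ from the walls. Here $C$ depends only on the group. The theorem also says exactly when a constant vanishes.

The proof has three parts. First we study the limit $q\to0$, which depends on a triple of alcoves. There we identify each structure constant with a Hilbert series. Next we show that the supports of the corresponding modules do not depend on the alcoves, and are nested according to the Bruhat order. Finally we write an elliptic constant as a combination of limiting constants of smaller triples, and use the nesting to show that the leading term dominates, uniformly in $q$.

\medskip
We now say what is taken from earlier work. Knutson and Zinn-Justin \cite{KZ} observed that the Segre normalization is the right one for multiplying $h$-deformed classes, and gave puzzle rules for motivic Segre classes on flag varieties of type $A$ with few steps. Sch\"urmann, Simpson and Wang \cite{SSW} determined the sign of the Euler characteristic of a general triple intersection of Schubert cells. Their theorem is the closest predecessor of ours; it corresponds to the non-equivariant limit $h\to1$. From them we take the use of Artin vanishing in both directions. The limits of elliptic classes as $q\to0$ are the twisted motivic Chern classes of Koncki and Weber \cite{KW}, which are $K$-theoretic stable envelopes with arbitrary slope; compare \cite{AO}. The vanishing theorem of Section \ref{sec:van} is a relative form of a theorem of Esnault and Viehweg \cite{EV}, deduced from Saito's theory in the manner of \cite{PS}. We do not obtain the best value of $C$, and for $q\neq0$ we treat only $G/B$; see Section \ref{sec:rem}.

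\section{Notation}

\begin{itemize}
\item $G$ is a simply-connected semisimple complex group, $B$ and $B^-$ are opposite Borel subgroups, and $\T=B\cap B^-$ has Lie algebra $\t$.
\item $W$ is the Weyl group, $R^+$ is the set of positive roots, $N=|R^+|$, and $\rho$, $\rho^\vee$ are the half sums of the positive roots and coroots.
\item $X=G/B$. The Schubert cells are $\mathring X_w=BwB/B$ and $\mathring X^w=B^-wB/B$, with closures $X_w$ and $X^w$.
\item $V$ is the unipotent radical of $B^-$. It is an affine space with coordinates $x_\alpha$ of weights $e^\alpha$, $\alpha\in R^+$.
\item For each $w$ we fix a reduced word $s_{j_1}\cdots s_{j_\ell}$. Then $f:Z_w\to X_w$ is the Bott--Samelson resolution, $D_1,\dots,D_\ell$ are its boundary divisors, and $\gamma_i=s_{j_\ell}\cdots s_{j_{i+1}}\alpha_{j_i}$.
\item For $a\in\t^*_\R$ we put $A_w(a)=\sum_i\langle a,\gamma_i^\vee\rangle D_i$. For integral $a$ this is a divisor of the pull-back of the homogeneous line bundle $\mathscr L(a)$; see \cite[\S4]{KRW}.
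\item $Z^w\to X^w$ and $A^w(a)$ are the $w_0$-translates of $Z_{w_0w}\to X_{w_0w}$ and $A_{w_0w}(a)$.
\item $\depth(a)=\min_{\gamma\in R^+}\operatorname{dist}(\langle a,\gamma^\vee\rangle,\Z)$. We call $a$ \emph{generic} if $\depth(a)>0$.
\item $y=-1/h$, and $\lambda_y(F)=\sum_py^p[\Lambda^pF]$.
\item For $u,v,w\in W$ and $g\in V$ we put
\[
d=\ell(u)+\ell(v)-\ell(w)-N,\qquad \Sigma_g=\mathring X_u\cap g\mathring X_v\cap\mathring X^w .
\]
\end{itemize}

\section{Elliptic structure constants}

\subsection{The classes}
Let
\[
\vt(x)=(x^{1/2}-x^{-1/2})\prod_{n\ge1}(1-q^nx)(1-q^n/x),\qquad
\delta(x,m)=\frac{\vt(xm)\vt'(1)}{\vt(x)\vt(m)} .
\]
The variety $Z_w$ is a tower of $\mathbb P^1$-bundles. For $p\in Z_w^\T$ let $\chi_i(p)$ be the character at $p$ of the $i$-th relative tangent bundle. It is the exponential of a root, and for $p\in D_i$ it is the normal character of $D_i$. By \cite[\S6]{KRW}, the local elliptic class of $X_w$ at $x\in W=X^\T$ is
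\begin{equation}\label{E}
E_w(a)_x=\sum_{\substack{p\in Z_w^\T\\ f(p)=x}}\ \prod_{i:\,p\notin D_i}\delta(\chi_i(p),h)\prod_{i:\,p\in D_i}\delta\big(\chi_i(p),q^{\langle a,\gamma_i^\vee\rangle}\big).
\end{equation}
We have written the K\"ahler parameter $h^\lambda$ of \cite{KRW} as $q^a$. The \emph{elliptic Segre class} is
\[
S_w(a)_x=E_w(a)_x\Big/\prod_{\alpha\in R^+}\delta(e^{-x\alpha},h).
\]
It vanishes unless $x\le w$, and it is nonzero for $x=w$. So these classes form a basis over the field of meromorphic functions of the parameters. Write $h=q^\eta$. The \emph{elliptic structure constants} are defined by
\begin{equation}\label{c}
S_u(a)\,S_v(b)=\sum_wc_{uv}^w(a,b)\,S_w(a+b-\eta\rho).
\end{equation}
The shift is dictated by the unit: the class of $X$ with empty boundary is $S_{w_0}(\eta\rho)=1$. By triangularity, $c_{uv}^w=0$ unless $w\le u$ and $w\le v$.

\subsection{The theorem}

\begin{theorem}\label{main}
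There is a constant $C=C(G)$ with the following property. Let $0<q<1$, let $h=q^\eta$ with $\eta>0$, and let $a$, $b$ and $a+b$ have depth at least $C\eta$. Then $c_{uv}^w(a,b)$ is regular and nonnegative at every point of $\exp\t_\R$ satisfying
\begin{equation}\label{range}
h<e^\alpha\le1\qquad\text{for all }\alpha\in R^+.
\end{equation}
Moreover:
\begin{enumerate}
\item If all $e^\alpha<1$, then $c_{uv}^w(a,b)>0$ if and only if $w\le u$ and $w\le v$.
\item If all $e^\alpha=1$, then $c_{uv}^w(a,b)>0$ if and only if $X_u\cap gX_v\cap X^w\ne\emptyset$ for general $g$.
\end{enumerate}
\end{theorem}

\begin{example}\label{sl2}
Let $G=\mathrm{SL}_2$ and $W=\{1,s\}$. Identify $a$ with $\langle a,\alpha^\vee\rangle$, and put $m=q^a$, $m'=q^b$, $\chi=e^{-\alpha}$. Then
\begin{align*}
c_{ss}^1&=\frac{\delta(\chi,m)\delta(\chi,m')}{\delta(\chi,h)}-\delta(\chi,mm'/h)\\
&=-\frac{\vt'(1)}{\vt(\chi h)}\cdot\frac{\vt(m/h)}{\vt(m)}\cdot\frac{\vt(m'/h)}{\vt(m')}\cdot\frac{\vt(\chi mm')}{\vt(mm'/h)},
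\end{align*}
as one sees by comparing quasi-periods and polar parts in $\chi$. The sign of $\vt(q^t)$ is $(-1)^{\lceil t\rceil}$. So in the range \eqref{range} the constant is positive if $a$, $b$, $a+b$ have depth greater than $\eta$. It is negative if $b$ and $a+b$ do, while $0<a<\eta$. Thus a collar of width proportional to $\eta$ has to be removed. Note also the pole at $e^\alpha=h$.
\end{example}

\section{A vanishing theorem}\label{sec:van}

A \emph{twisted pair} $(Z,A)$ is a smooth variety $Z$ of pure dimension, with a real divisor $A$ whose support $D$ has simple normal crossings and none of whose coefficients along $D$ is an integer. Put
\[
L_A=\O_Z(-\lceil A\rceil),\qquad \mC(Z,A)=\lambda_y\big(\Omega^1_Z(\log D)\big)\cdot[L_A].
\]
If $\T$ acts on the pair, then $L_A$ is linearized as a sheaf of rational functions.

Let $\pi:Z\to\mathbb A^k$ be a projective morphism, and let $\C[x,\xi]$ be the coordinate ring of $T^*\mathbb A^k$. Consider the Koszul complex
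\[
\mathscr K^p(Z,A)=\Omega^p_Z(\log D)\otimes L_A\otimes_\C\C[\xi],\qquad \partial=\sum_j\xi_j\,\pi^*dx_j\wedge .
\]

\begin{proposition}\label{van}
Suppose that $U=Z\setminus D$ is affine, and that $rA=\operatorname{div}\Phi$ for some integer $r>0$ and rational function $\Phi$. Let $n=\dim Z$. Then $\mathbb H^i(Z,\mathscr K^\bullet)=0$ for $i\ne n$. The $\C[x,\xi]$-module $M=\mathbb H^n(Z,\mathscr K^\bullet)$ is finitely generated. Its support is the support of the characteristic cycle of the constructible function $g\mapsto\chi(U\cap\pi^{-1}(g))$.
\end{proposition}

\begin{proof}
The connection $d-d\Phi/(r\Phi)$ on $L_A$ has logarithmic poles. Its residues are the coefficients of $\lceil A\rceil-A$, which lie in $(0,1)$. So it defines a rank one local system $\mathbb L$ of finite order on $U$, with nontrivial monodromy around each component of $D$. Consequently $j_!\mathbb L=Rj_*\mathbb L$ for the inclusion $j:U\to Z$, and
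\[
\mathcal P:=R(\pi|_U)_!\,\mathbb L[n]=R(\pi|_U)_*\,\mathbb L[n].
\]
Since $\pi|_U$ is affine, Artin vanishing \cite[\S4.1]{BBD} shows that $\mathcal P$ is perverse.

The right $\mathscr D$-module of $Rj_*\mathbb L[n]$ is $\mathcal M=\omega_Z\otimes L_A(*D)$. Give it the filtration generated by $\omega_Z(D)\otimes L_A$. Since $\mathbb L$ is a summand of the direct image of the constant sheaf from a cyclic \'etale cover of $U$, this filtered module is, up to a shift of the filtration, a direct summand of one underlying a mixed Hodge module. It has the filtered resolution
\[
\Omega_Z^{n+\bullet}(\log D)\otimes L_A\otimes\mathscr D_Z\longrightarrow\mathcal M ;
\]
see \cite[\S\S3.10, 3.11]{Sa} for both statements. Hence the filtered direct image of $\mathcal M$ is
\[
R\pi_*\big(\Omega_Z^{n+\bullet}(\log D)\otimes L_A\otimes\pi^*\mathscr D_{\mathbb A^k}\big),
\]
and its associated graded complex is $R\pi_*\mathscr K^\bullet[n]$.

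Saito's theorem \cite[Theorem 2.14]{Sa} says that a projective direct image is strict, that is, taking cohomology commutes with taking the associated graded. As $\mathcal P$ is perverse, the only cohomology is in degree $0$. So the vanishing holds, and $M$ is the associated graded of a good filtration on the $\mathscr D$-module of $\mathcal P$. Its support is that of the characteristic cycle of $\mathcal P$. This cycle is determined by the Euler characteristics of the stalks \cite[Chapter IX]{KS}, which are $(-1)^n\chi(U\cap\pi^{-1}(g))$.
\end{proof}

For $k=0$ the proposition says that $H^i(Z,\Omega^p(\log D)\otimes L_A)=0$ unless $p+i=n$. By Riemann--Roch, the dimensions of the remaining groups add up to $(-1)^n\chi(U)$.

\section{Structure constants at the cusp}\label{sec:cusp}

We work in localized equivariant $K$-theory, with $\lambda_y(\Omega^1_X)$ inverted. Push-forward to a point is denoted by $\chi_\T$.

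\subsection{Twisted classes}
For generic $a$, both $(Z_w,A_w(a))$ and $(Z^w,A^w(-a))$ are twisted pairs. Define
\[
s_w(a)=\frac{f_*\mC(Z_w,A_w(a))}{\lambda_y(\Omega^1_X)},\qquad
t^w(a)=f_*\mC(Z^w,A^w(-a)).
\]
These classes depend only on the alcove of $a$. So in this section and the next we may assume that all weights are rational. If $a$, $b$, $a+b$ are generic, define $k_{uv}^w=k_{uv}^w(a,b)$ by
\[
s_u(a)\,s_v(b)=\sum_wk_{uv}^w\,s_w(a+b).
\]

Suppose that two twisted pairs $(Z_1,A_1)$, $(Z_2,A_2)$ map to $X$, and that every stratum of the first is transversal to every stratum of the second. Then $Z=Z_1\times_XZ_2$, with the sum $A$ of the pull-backs of $A_1$ and $A_2$, is a twisted pair, and the fibre square is Tor-independent. The logarithmic cotangent bundle of $Z$ is the quotient of the sum of those of $Z_1$ and $Z_2$ by $\Omega^1_X$. Therefore, on $Z$,
\begin{equation}\label{prod}
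\mC(Z,A)=\mC(Z_1,A_1)\,\mC(Z_2,A_2)\big/\lambda_y(\Omega^1_X).
\end{equation}

This applies to $Z_u^w:=Z_u\times_XZ^w$. Indeed, the strata of $Z_u$ are $B$-stable, those of $Z^w$ are $B^-$-stable, and $\mathfrak b+\mathfrak b^-=\mathfrak g$. The complement of the boundary in $Z_u^w$ is the affine variety $\mathring X_u\cap\mathring X^w$.

\begin{lemma}\label{dual}
For generic $a$, the number $\chi_\T(X,s_u(a)\,t^w(a))$ is $1$ if $u=w$, and $0$ otherwise.
\end{lemma}

\begin{proof}
By \eqref{prod} it equals $\chi_\T(\mC(Z_u^w,A))$, where $A=A_u(a)+A^w(-a)$. A multiple of $A$ is principal, so Proposition \ref{van} applies with $k=0$. If $u\neq w$, then $\mathring X_u\cap\mathring X^w$ has no $\T$-fixed point, so its Euler characteristic is $0$. Hence all the cohomology groups vanish. If $u=w$, then $Z_u^w$ is a reduced point and the boundary is empty.
\end{proof}

\subsection{The module of a triple}
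The map $V\times Z_v\to X$, $(g,z)\mapsto gf(z)$, is $\T$-equivariant. It is a submersion on every stratum, since the strata of $Z_v$ are $B$-stable and $\operatorname{Lie}V+\mathfrak b=\mathfrak g$. So we get a twisted pair
\[
\mathcal Z=Z_u^w\times_X(V\times Z_v),\qquad \mathcal A=A_u(a)+A_v(b)+A^w(-a-b),
\]
of dimension $d+N$, with a projective morphism $\pi:\mathcal Z\to V$. The complement of the boundary is closed in $V\times\mathring X_u\times\mathring X_v\times\mathring X^w$, hence affine. Its fibre over $g$ is $\Sigma_g$. The bundles $\mathscr L(\cdot)$ are $G$-equivariant and the three weights add up to zero, so a multiple of $\mathcal A$ is principal.

Proposition \ref{van} now gives a finitely generated module $M_{uv}^w=M_{uv}^w(a,b)$ over $\C[x_\alpha,\xi_\alpha]$. We grade it by giving $x_\alpha$ the weight $e^\alpha$, $\xi_\alpha$ the weight $he^{-\alpha}$, and $p$-forms the additional weight $h^{-p}$. Its Hilbert series $\ch M_{uv}^w$ converges in the region
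\begin{equation}\label{open}
h<e^\alpha<1\qquad(\alpha\in R^+).
\end{equation}

\begin{theorem}\label{cusp}
Let $a$, $b$, $a+b$ be generic. Then
\[
(-1)^d\,k_{uv}^w=h^Ne^{-2\rho}\prod_{\alpha\in R^+}(1-e^\alpha)\cdot\ch M_{uv}^w .
\]
This function is regular in the range \eqref{range}. Its value at $1\in\T$ is $\sum_pn_ph^{-p}$, where the $n_p$ are nonnegative integers with sum $(-1)^d\chi(\Sigma_g)$ for general $g$.
\end{theorem}

\begin{proof}
By Lemma \ref{dual}, $k_{uv}^w=\chi_\T(X,s_u(a)s_v(b)t^w(a+b))$. Restriction to $g=1$ identifies $K_\T(X\times V)$ with $K_\T(X)$, and $K_\T(V)$ with $K_\T(\mathrm{pt})$. The family $V\times Z_v$ is flat over $V$. So \eqref{prod} and base change give
\begin{equation}\label{push}
\pi_*\mC(\mathcal Z,\mathcal A)=k_{uv}^w\cdot\lambda_y(\Omega^1_V)=k_{uv}^w\prod_{\alpha\in R^+}(1-e^\alpha/h).
\end{equation}
The left side is a Laurent polynomial, which proves regularity. Take the graded Euler characteristic of $\mathscr K^\bullet(\mathcal Z,\mathcal A)$. By Proposition \ref{van},
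\[
(-1)^{d+N}\ch M_{uv}^w=\frac{\pi_*\mC(\mathcal Z,\mathcal A)}{\prod_\alpha(1-e^\alpha)(1-he^{-\alpha})}.
\]
The formula follows, since $1-e^\alpha/h=-(e^\alpha/h)(1-he^{-\alpha})$.

Over a general $g$, all strata of $\mathcal Z$ are smooth over $V$. Taking ranks in \eqref{push}, we see that the value of $k_{uv}^w$ at $1$ is the Euler characteristic of the class $\mC$ of the fibre $\mathcal Z_g$. Now apply Proposition \ref{van} to $\mathcal Z_g$, and put $n_p=\dim H^{d-p}(\mathcal Z_g,\Omega^p(\log)\otimes L_{\mathcal A})$.
\end{proof}

The $n_p$ are the Hodge numbers of a rank one unitary local system on $\Sigma_g$.

\begin{example}
In Example \ref{sl2} take $a,b>0$ with $a+b<1$. Then $d=1$ and $-k_{ss}^1=(1-h)/(1-he^{-\alpha})$. Up to the factor $e^\alpha/h$, the series $\ch M_{ss}^1$ is the Hilbert series of $\C[x,\xi]/(x\xi)$.
\end{example}

\section{Characteristic varieties and the Bruhat order}

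Let $\Ch_{uv}^w\subset T^*V$ be the support of $M_{uv}^w(a,b)$. By Proposition \ref{van} it is determined by the function $g\mapsto\chi(\Sigma_g)$. In particular, it depends neither on $a,b$ nor on the reduced words. Write $(u',v',w')\preceq(u,v,w)$ if $u'\le u$, $v'\le v$ and $w'\ge w$.

\begin{proposition}\label{mono}
If $(u',v',w')\preceq(u,v,w)$, then $\Ch_{u'v'}^{w'}\subset\Ch_{uv}^w$.
\end{proposition}

\begin{proof}
We may assume that only one index changes, and that its length changes by one. Suppose it is $u$. The other two cases are the same, with $b$ or $-a-b$ in the role of $a$.

A reduced word for $u'$ is obtained by deleting a letter, say the $i$-th, from the word for $u$. Then $D_i=Z_{u'}$, and the preimage of $D_i$ in $\mathcal Z$ is the variety $\mathcal Z'$ of the triple $(u',v,w)$.

Choose $a_0$ with $\langle a_0,\gamma_i^\vee\rangle=0$ and $\langle a_0,\gamma^\vee\rangle\notin\Z$ for all other positive roots $\gamma$. Choose $b$ so that $b$ and $a_0+b$ are generic. Let $a_+$ and $a_-$ be close to $a_0$, with $\pm\langle a_\pm,\gamma_i^\vee\rangle>0$. The corresponding divisors satisfy
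\[
\lceil\mathcal A_+\rceil=\lceil\mathcal A_-\rceil+\mathcal Z'.
\]
The roots attached to the word for $u'$ are $s_{\gamma_i}\gamma_j$ for $j<i$, and $\gamma_j$ for $j>i$. Since $s_{\gamma_i}a_0=a_0$, the restriction of $L_{\mathcal A_-}$ to $\mathcal Z'$ is the line bundle which defines $M_{u'v}^w(a_-,b)$. Let $\mathscr K'$ be the corresponding Koszul complex on $\mathcal Z'$.

We have exact sequences of complexes
\begin{gather*}
0\to\mathscr K(\mathcal Z,\mathcal A_+)\to\mathscr K(\mathcal Z,\mathcal A_-)\to\mathscr Q\to0,\\
0\to\mathscr K'\to\mathscr Q\to\mathscr K'[-1]\to0.
\end{gather*}
Here $\mathscr Q$ is the restriction of $\mathscr K(\mathcal Z,\mathcal A_-)$ to $\mathcal Z'$, and the last map is the residue. Put $n=d+N$. By Proposition \ref{van}, the hypercohomology of $\mathscr K'$ is concentrated in degree $n-1$, and that of $\mathscr K(\mathcal Z,\mathcal A_\pm)$ in degree $n$. Hence
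\[
M_{u'v}^w(a_-,b)=\mathbb H^{n-1}(\mathscr Q)\hookrightarrow M_{uv}^w(a_+,b).\qedhere
\]
\end{proof}

\begin{corollary}\label{dom}
Let $a$, $b$, $a+b$ be generic, and let $(u',v',w')\preceq(u,v,w)$. There is a Laurent polynomial $Q$, with nonnegative coefficients, such that $|k_{u'v'}^{w'}|\le Q\,|k_{uv}^w|$ throughout the range \eqref{range}.
\end{corollary}

\begin{proof}
Let $I\subset\mathcal R=\C[x,\xi]$ be the annihilator of $M_{uv}^w$. Homogeneous generators give an embedding of $\mathcal R/I$ in a finite sum of shifts of $M_{uv}^w$. By Proposition \ref{mono}, a power of $I$ kills $M_{u'v'}^{w'}$. So that module has a finite filtration whose factors are quotients of shifts of $\mathcal R/I$. Thus $\ch M_{u'v'}^{w'}\le Q\ch M_{uv}^w$ coefficientwise, for some $Q$. Theorem \ref{cusp} gives the claim in the region \eqref{open}, and continuity extends it to \eqref{range}.
\end{proof}

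\begin{corollary}\label{strict}
Let $a$, $b$, $a+b$ be generic.
\begin{enumerate}
\item At a point of \eqref{open}, $k_{uv}^w\neq0$ if and only if $w\le u$ and $w\le v$.
\item At $1\in\T$, with $0<h<1$, $k_{uv}^w\ne0$ if and only if $X_u\cap gX_v\cap X^w\ne\emptyset$ for general $g$.
\end{enumerate}
\end{corollary}

\begin{proof}
The conditions are necessary, by triangularity and by Theorem \ref{cusp}. For sufficiency in (1), note that $(w,w,w)\preceq(u,v,w)$ and that $k_{ww}^w=s_w(a)|_w$ is not identically zero. So $M_{uv}^w\ne0$ by Proposition \ref{mono}, and its Hilbert series is positive.

For (2), take a minimal triple $(u',v',w')\preceq(u,v,w)$ whose intersection of cells is nonempty for general $g$. By minimality this intersection is also the intersection of the closures. It is thus affine and projective, hence finite, and its Euler characteristic is positive. Now apply Theorem \ref{cusp} and Corollary \ref{dom}.
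\end{proof}

\section{From the cusp to all $q$}

Put
\begin{gather*}
L=-\log q,\qquad s=-\log h=\eta L,\\
\Delta=L\cdot\min\{\depth(a),\depth(b),\depth(a+b)\}.
\end{gather*}
The hypothesis of Theorem \ref{main} reads $\Delta\ge Cs$. We prove the following more precise statement.

\begin{theorem}\label{ratio}
Let $c^0=(1+y)^{-d}\,k_{uv}^w(a,b)$. There is a constant $C=C(G)$ such that, if $\Delta\ge Cs$, then $c_{uv}^w(a,b)$ is regular in the range \eqref{range}, and there
\[
|c_{uv}^w(a,b)-c^0|\le\frac{Cs}{2\Delta}\,e^{-\Delta/16}\,c^0 .
\]
\end{theorem}

Since $1+y<0$, Theorem \ref{cusp} gives $c^0\ge0$. So Theorem \ref{ratio} gives $\frac12c^0\le c_{uv}^w\le\frac32c^0$. Together with Corollary \ref{strict}, this proves Theorem \ref{main}. It also shows that $c^0$ is the limit of $c_{uv}^w$ as $q\to0$ with $a,b,h$ fixed.

\subsection{Theta functions}
For $t\notin\Z$ define $\varphi$ and $\varphi_t$ by
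\begin{equation}\label{phi}
\delta(\chi,h)=\frac{1+y\chi^{-1}}{(1+y)(1-\chi^{-1})}\,\varphi(\chi),\qquad
\delta(\chi,q^t)=\frac{\chi^{-\lceil t\rceil}}{1-\chi^{-1}}\,\varphi_t(\chi).
\end{equation}

\begin{lemma}\label{theta}
We have $\varphi(1)=\varphi_t(1)=1$. Suppose that $6s\le\Delta_0\le L\cdot\operatorname{dist}(t,\Z)$. Then $\varphi$ and $\varphi_t$ are holomorphic and nonzero on the annulus $|\log|\chi||<3s$. For $\chi=e^\tau$ with $|\tau|\le2s$,
\[
|\log\varphi(\chi)|+|\log\varphi_t(\chi)|\le K_0\,\frac{s}{\Delta_0}\,e^{-\Delta_0/4},
\]
where $K_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Since $\delta(\chi,qm)=\chi^{-1}\delta(\chi,m)$, we may assume that $q^t=e^{-r}$ with $\Delta_0\le r\le L-\Delta_0$. Put
\[
\Pi(x)=\prod_{n\ge1}\frac{(1-q^nx)(1-q^n/x)}{(1-q^n)^2},\qquad
\Theta(x)=\prod_{n\ge0}(1-q^nx)(1-q^{n+1}/x).
\]
Then
\[
\varphi(\chi)=\frac{\Pi(\chi h)}{\Pi(\chi)\Pi(h)},\qquad
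\varphi_t(\chi)=\frac{\Theta(\chi e^{-r})}{\Theta(e^{-r})\Pi(\chi)} .
\]
This gives everything except the estimate. Let $\chi=e^\tau$ with $|\tau|\le3s\le\Delta_0/2$. Expanding the logarithms, we get
\begin{align*}
\log\frac{\Theta(\chi e^{-r})}{\Theta(e^{-r})}
&=-\sum_{j\ge1}\frac{(\chi^j-1)(e^{-jr}-e^{-j(L-r)})}{j(1-e^{-jL})}\\
&\qquad-\sum_{j\ge1}\frac{(\chi^j+\chi^{-j}-2)e^{-j(L-r)}}{j(1-e^{-jL})},\\
\log\Pi(\chi)&=-\sum_{j\ge1}\frac{(\chi^j+\chi^{-j}-2)e^{-jL}}{j(1-e^{-jL})}.
\end{align*}
Use the inequalities
\begin{gather*}
|\chi^j-1|\le j|\tau|e^{j|\tau|},\qquad |\chi^j+\chi^{-j}-2|\le j^2|\tau|^2e^{j|\tau|},\\
|e^{-jr}-e^{-j(L-r)}|\le e^{-j\Delta_0}(1-e^{-jL}),\qquad (1-e^{-jL})^{-1}\le1+(jL)^{-1}.
\end{gather*}
They bound each of the two logarithms by
\[
\sum_{j\ge1}e^{-j\Delta_0/2}\big(|\tau|+|\tau|^2(j+L^{-1})\big).
\]
The estimate follows, since $L\ge\Delta_0$ and
\[
\sum_{j\ge1}e^{-j\Delta_0/2}\le\frac2{\Delta_0}e^{-\Delta_0/4},\qquad
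\sum_{j\ge1}je^{-j\Delta_0/2}\le\frac{16}{\Delta_0^2}e^{-\Delta_0/4}.\qedhere
\]
\end{proof}

\subsection{The transition matrix}
Adding an integral weight $\nu$ to $a$ multiplies the term of $p$ in \eqref{E} by the character of $\O(-A_w(\nu))$ at $p$, which is $e^{x\nu-w\nu}$. The same happens to $s_w(a)$. So $c_{uv}^w$ and $c^0$ are multiplied by one and the same character, and likewise for $b$. We may therefore assume that $a$ and $b$ lie in a fixed bounded set. Then only finitely many alcoves occur. From now on $K$ denotes constants that depend only on $G$, and $C$ is taken large compared with them.

Let $(\tilde e,e_0)$ be one of the pairs
\[
(a,a),\qquad(b,b),\qquad(a+b-\eta\rho,\ a+b).
\]
For large $C$, the weight $\tilde e$ lies in the alcove of $e_0$, and $L\cdot\depth(\tilde e)\ge\Delta/2$. Define a matrix $P$ by
\begin{equation}\label{P}
S_w(\tilde e)=(1+y)^{N-\ell(w)}\sum_{w'\le w}P_{ww'}\,s_{w'}(e_0).
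\end{equation}

\begin{lemma}\label{trans}
The matrix $P$ is holomorphic near the range \eqref{range}. There the entries of $P-\mathrm{Id}$ are bounded by $Ke^{Ks}\varepsilon$, where $\varepsilon=(s/\Delta)e^{-\Delta/8}$.
\end{lemma}

\begin{proof}
Let $T_i$ be the relative tangent bundles of the tower $Z_w$. Let $F_\alpha$ be the line bundles in the standard filtration of $f^*TX$. Put
\[
\Psi=\prod_i\frac{\varphi(T_i)\,\varphi_{\langle\tilde e,\gamma_i^\vee\rangle}(\O(D_i))}{\varphi(\O(D_i))}\ \prod_{\alpha\in R^+}\varphi(F_\alpha)^{-1},
\]
understood through its values $\Psi_p$ at the fixed points. The character of $\O(D_i)$ at $p$ is $\chi_i(p)$ if $p\in D_i$, and $1$ otherwise. So \eqref{E}, \eqref{phi} and the localization formula give
\[
S_w(\tilde e)=(1+y)^{N-\ell(w)}\,\frac{f_*\big(\mC(Z_w,A_w(e_0))\cdot\Psi\big)}{\lambda_y(\Omega^1_X)} .
\]
By Lemma \ref{theta}, with $\Delta_0=\Delta/2$, the function $\Psi$ is a locally uniform limit of Laurent polynomials in line bundles, on the region where all $|\log|e^\alpha||<3s$. Apply Lemma \ref{dual} and \eqref{prod} to these Laurent polynomials, and pass to the limit. With $Z=Z_w^{w'}$ and $A=A_w(e_0)+A^{w'}(-e_0)$, we get
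\begin{equation}\label{loc}
(P-\mathrm{Id})_{ww'}=\sum_{p\in Z^\T}\frac{\mC(Z,A)|_p}{\lambda_{-1}(T_p^*Z)}\,(\Psi_p-1).
\end{equation}
If $\Psi$ is replaced by a Laurent polynomial, the right side is holomorphic on $\T$, because $Z$ is projective. These functions converge locally uniformly away from the divisors $e^\alpha=1$. By the maximum principle they also converge across these divisors. So $P$ is holomorphic.

Let $\exp z$, $z\in\t_\R$, satisfy \eqref{range}. Put $\sigma=\min(s,1)/N$. Choose $r\in[\sigma/2,\sigma]$ at distance at least $\sigma/4N$ from each of the $N$ numbers $|\alpha(z)|/\alpha(\rho^\vee)$. We estimate \eqref{loc} on the circle $\exp(z+t\rho^\vee)$, $|t|=r$. On this circle every root $\beta$ satisfies
\[
\sigma/4N\le|\beta|\le2s,\qquad|\operatorname{Im}\beta|\le1 .
\]
The weights of $T_pZ$ are roots. So each of the $\dim Z$ factors of the denominator is at least $\sigma/K$ in absolute value. The weights of the logarithmic cotangent space are roots or zero. So each of the $\dim Z$ factors of its class $\lambda_y$ is at most $K\sigma e^{Ks}$. The character of $L_A$ is at most $e^{Ks}$, and $|\Psi_p-1|\le K\varepsilon$ by Lemma \ref{theta}. The powers of $\sigma$ cancel, which gives the required bound on the circle. The maximum principle gives it at the centre.
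\end{proof}

\subsection{Proof of Theorem \ref{ratio}}
Let $P$, $P'$, $P''$ be the matrices \eqref{P} of the three pairs. For large $C$ we have $e^{Ks}\varepsilon\le1/C$. So $P''$ is invertible near the range \eqref{range}, and its inverse is triangular and satisfies the estimate of Lemma \ref{trans}. Substituting \eqref{P} in \eqref{c}, we obtain
\[
(1+y)^d\,c_{uv}^w=\sum_{(u',v',w')\preceq(u,v,w)}P_{uu'}\,P'_{vv'}\;k_{u'v'}^{w'}\;(P''^{\,-1})_{w'w}.
\]
In particular $c_{uv}^w$ is regular.

Only finitely many polynomials $Q$ of Corollary \ref{dom} occur, and each is at most $Ke^{Ks}$ in the range \eqref{range}. So every $k_{u'v'}^{w'}$ in the sum is at most $Ke^{Ks}|k_{uv}^w|$ in absolute value. By Lemma \ref{trans},
\[
\big|(1+y)^dc_{uv}^w-k_{uv}^w\big|\le Ke^{Ks}\,\frac s\Delta\,e^{-\Delta/8}\,|k_{uv}^w| .
\]
Divide by $|1+y|^d$ and take $C\ge16K$. Then $e^{Ks}\le e^{\Delta/16}$ and $K\le C/2$, and the theorem follows. \qed

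\section{Remarks}\label{sec:rem}

\subsection{The width of the collar}
Our proof does not give an explicit $C$, since we have no explicit bound for the polynomials $Q$. By Example \ref{sl2}, for $\mathrm{SL}_2$ every $C>1$ works and no $C<1$ does. We do not know whether $C$ can be chosen independently of $G$.

\subsection{Euler characteristics}
By Theorem \ref{cusp} and Corollary \ref{strict}, a nonempty general triple intersection of Schubert cells in $G/B$ satisfies $(-1)^d\chi(\Sigma_g)>0$. So for full flag varieties the inequality of \cite{SSW} is strict.

\subsection{Partial flag varieties}
Section \ref{sec:cusp} applies without change to $G/P$, with the resolutions of \cite[\S6]{KRW}. One takes $W_P$-invariant weights, and requires genericity only for the roots outside the Levi subgroup. Thus positivity at the cusp holds for every $G/P$. Proposition \ref{mono}, however, needs to cross one boundary divisor at a time, and it fails already for $\mathbb P^2$: the complement of three general lines has Euler characteristic zero, although it has a point as a boundary stratum. We have not determined the region of positivity for $G/P$ when $q\neq0$.

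\end{document}
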